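\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\EE}{\mathcal{E}}

\title[Kato smoothing for pair interactions]
{Kato smoothing and critical well-posedness\\
for Schr\"odinger equations\\
with self-generated magnetic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
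We extend Kato's theory of smooth perturbations to cubic equations.
The assumptions are a smoothing estimate for two particles and a
resolvent estimate for three.

As an application we prove that the Chern--Simons--Schr\"odinger
system is locally well posed in the critical space $L^2(\R^2)$, for
data of any size and without symmetry. Small solutions are global,
satisfy the Strichartz estimates and scatter. We also deduce that
Schr\"odinger maps from $\R^2$ to $\Sp^2$ are locally well posed in the
energy space, for data of any energy and degree.
\end{abstract}
\maketitle

\section{Introduction}

Kato's theory \cite{Kato} studies a perturbed operator $H+G^*SG$, with
$S$ bounded, through one property of the factor $G$: the function
$t\mapsto Ge^{-itH}f$ is square integrable. A uniform bound for
$G(H-z)^{-1}G^*$, called supersmoothness in \cite{KY}, gives the same
control of the Duhamel integral. Rodnianski and Schlag \cite{RS} turned
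this into a method for proving Strichartz estimates. It was applied to
large magnetic potentials by Erdo\u gan, Goldberg and Schlag \cite{EGS}
for the Schr\"odinger equation, and by D'Ancona \cite{DA} for the wave
equation. For recent work on critical magnetic potentials in the plane
see \cite{DGZ}, \cite{YZ}.

In these papers the potential is prescribed and static. In a gauge
theory it is produced by the solution. At the critical regularity it
is then rough and time dependent, and it has no center around which to
place a weight. The basic example is the Chern--Simons--Schr\"odinger
system of Jackiw and Pi \cite{JP} on $\R^{1+2}$. In the Coulomb gauge
it reads
\begin{equation}\label{eq:css}
  \begin{gathered}
  i\partial_tu=-(\nabla+iA)^2u+A_0u-g|u|^2u,\\
  A=-\tfrac12\,a*|u|^2,\qquad
  A_0=a*\Im\big(\bar u(\nabla+iA)u\big),\qquad
  a(x)=\frac{x^\perp}{2\pi|x|^2}.
  \end{gathered}
\end{equation}
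Here $g\in\R$, $x^\perp=(-x_2,x_1)$, and the convolution of $a$ with a
vector field includes the scalar product. The $L^2$ norm is conserved
and is invariant under the scaling of the equation.

Local well-posedness was proved in $H^2$ by Berg\'e, de Bouard and Saut
\cite{BBS}, and in $H^1$ by Lim \cite{Lim}. Liu, Smith and Tataru
\cite{LST} reached $H^s$, $s>0$, for small data and in a different
gauge. Oh and Pusateri \cite{OP} proved scattering for small, regular
and localized data. In $L^2$ there is a theory for equivariant
solutions, due to Liu and Smith \cite{LS}; under that symmetry the
derivative disappears from the nonlinearity. To our knowledge, the
critical problem without symmetry has remained open even for small
data, and no result for large data was available below $H^1$.

We apply Kato's theory to the function $u\otimes u$ rather than to $u$.
Let $r$ be the relative position of two points of the plane, and let
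$L$ be their relative angular momentum. The cubic magnetic terms in
\eqref{eq:css} come from the Aharonov--Bohm pair interaction
$L/|r|^2$. This factors as $GSG$ with
\begin{equation*}
  G=|r|^{-1}|L|^{\frac12},
\end{equation*}
and $G$ is Kato smooth. Smoothness bounds the first Picard iterate, but
it leaves no room to iterate. Our first goal is to show, in an abstract
setting, that one more estimate is enough:
\begin{center}
  smoothing for two particles $+$ a resolvent bound for three\\
  $\implies$ smoothing for the nonlinear flow.
\end{center}
See Section \ref{sec:abstract}, in particular Theorem \ref{the:linear}.
In Section \ref{sec:applications} we verify the resolvent bound for the
operator $G$ above, and we obtain our main result. A pair $(p,q)$ is
\emph{admissible} if $\frac1p+\frac1q=\frac12$ and $2<p\le\infty$.

\begin{theorem}\label{the:main}
Let $g\in\R$.

(i) For every $u_0\in L^2(\R^2)$ there are $T>0$ and a ball
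$\UU\subset L^2$ centered at $u_0$ with the following properties. For
each datum $f\in\UU\cap H^2$, equation \eqref{eq:css} has a unique
solution in $C([-T,T];H^2)$. The solution map extends to a Lipschitz and
real analytic map
\begin{equation*}
  \UU\to C([-T,T];L^2)\cap L^p([-T,T];L^q)
\end{equation*}
for every admissible $(p,q)$.

(ii) On a small ball centered at $0$ the same holds on the whole time
axis. These solutions satisfy $\|u\|_{L^pL^q}\lesssim\|f\|_{L^2}$ and
they scatter: $e^{-it\Delta}u(t)$ converges in $L^2$ as
$t\to\pm\infty$.

(iii) If $g<1$ and $(1+|x|)u_0\in L^2$, with no restriction on the size,
then the solution is global, belongs to $L^pL^q$ for every admissible
$(p,q)$, and scatters.
\end{theorem}

The proof also covers systems with several components. One of these
governs the derivatives of a Schr\"odinger map
\begin{equation}\label{eq:sm}
  \partial_t\phi=\phi\times\Delta\phi,\qquad
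  \phi:\R\times\R^2\to\Sp^2 .
\end{equation}
Let $\EE$ be the space of maps $\R^2\to\Sp^2$ with $\nabla\phi\in L^2$,
with the distance
$\|\nabla(\phi-\phi')\|_{L^2}+\|\phi-\phi'\|_{L^2(|x|<1)}$. We call a
map \emph{smooth} if it differs from a constant by a function in
$\bigcap_mH^m$. Smooth maps are dense in $\EE$ by \cite{SU}.

\begin{theorem}\label{the:maps}
For every $\phi_0\in\EE$ there are $T>0$ and a neighborhood
$\mathcal O\subset\EE$ of $\phi_0$ such that the solutions of
\eqref{eq:sm} with smooth data in $\mathcal O$ remain smooth on
$[-T,T]$. The solution map extends to a continuous map
$\mathcal O\to C([-T,T];\EE)$. If the energy of $\phi_0$ is small, $T$
is arbitrary.
\end{theorem}

Global regularity for small energy is the two dimensional case of the
theorem of Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}, whose proof
uses the caloric gauge. For large energy and no symmetry, the critical
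results we know of are conditional on a space-time bound; see
\cite{DS}.

\begin{remark}
The rough solutions are unique as limits of regular ones, and they
solve the equations weakly (see \eqref{eq:weak}). We do not prove
unconditional uniqueness. Nor do we determine the long time behavior of
general large data in $L^2$ or in $\EE$.
\end{remark}

\begin{remark}
Several ingredients have earlier sources. The cancellation between the
two cubic magnetic terms was found and used in \cite{OP}. Angular gains
in Kato smoothing go back to Hoshiro \cite{Ho} and Sugimoto \cite{Su}.
Resolvent bounds between two different pairs were used by Iorio and
O'Carroll \cite{IO} for linear $N$-body systems. The idea of propagating
a bilinear $L^2$ bound for the nonlinear solution itself appears in
\cite{PV} and \cite{IT}. Lemma \ref{lem:lyons} is a case of Lyons'
extension theorem \cite{Ly}; rough paths were applied to a dispersive
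equation by Gubinelli \cite{Gu}. The commutator argument of Section
\ref{sub:large} is of the type introduced by Doi \cite{Doi}.
\end{remark}

\section{Abstract Kato smoothing for pair interactions}
\label{sec:abstract}

In this section $\HH=L^2(X)$ is separable and $H$ is a selfadjoint
operator on $\HH$. Scalar products are linear in the first argument. We
denote by $H_2$ and $H_3$ the sums of the copies of $H$ acting on each
variable in $L^2(X^2)$ and $L^2(X^3)$. If $G$ acts on $L^2(X^2)$, then
$G_{12}$ and $G_{13}$ are its copies acting on the indicated variables
in $L^2(X^3)$. We call $(p,q)$ a \emph{Strichartz pair} if $p>2$ and
$\|e^{-itH}f\|_{L^pL^q}\lesssim\|f\|$.

\begin{definition}\label{def:pair}
Let $G$ be a selfadjoint operator on $L^2(X^2)$ which commutes with the
exchange of the two variables. We say that $G$ is \emph{pair smooth} if
\begin{equation}\label{eq:two}
  \|Ge^{-itH_2}\Psi\|_{L^2(\R;L^2)}\le C\|\Psi\|
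\end{equation}
and, for all $z\notin\R$, $\kappa\in D(G_{12})$, $\kappa'\in D(G_{13})$,
\begin{equation}\label{eq:three}
  |((H_3-z)^{-1}G_{12}\kappa,G_{13}\kappa')|\le C\|\kappa\|\|\kappa'\|.
\end{equation}
\end{definition}

\begin{remark}
Let $\kappa(t)$, $\kappa'(t)$ be compactly supported, and square
integrable in the graph norms. Then \eqref{eq:three} implies
\begin{equation}\label{eq:threet}
  \Big|\iint_{s<t}(e^{-i(t-s)H_3}G_{12}\kappa(s),G_{13}\kappa'(t))
  \,ds\,dt\Big|\le C\|\kappa\|_{L^2L^2}\|\kappa'\|_{L^2L^2}.
\end{equation}
To see this, insert the factor $e^{-\epsilon(t-s)}$, apply Plancherel's
theorem in time and let $\epsilon\downarrow0$.
\end{remark}

We need two lemmas on functions of time. A \emph{control} on an interval
$I$ is a finite measure $\omega\ge0$ which has a density. Given strongly
continuous functions $B_j(t)$, with values in the bounded real-linear
operators on $\HH$, and a compact interval $J\subset I$, we write
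\begin{equation*}
  Z_J(B_m,\dots,B_1)=\int_{t_1<\dots<t_m,\ t_j\in J}
  B_m(t_m)\cdots B_1(t_1)\,dt_1\cdots dt_m .
\end{equation*}

\begin{lemma}\label{lem:lyons}
Let $\mathcal F$ be a family of such functions. Assume that
\begin{equation*}
  \|Z_J(B)\|\le\omega(J)^{\frac12},\qquad \|Z_J(B',B)\|\le\omega(J)
\end{equation*}
for all $J$ and all $B,B'\in\mathcal F$. Then, with an absolute constant
$C_0$,
\begin{equation*}
  \|Z_J(B_m,\dots,B_1)\|\le c_m\,\omega(J)^{\frac m2},\qquad
  c_m=C_0^{m-1}(m!)^{-\frac14},
\end{equation*}
for all $m\ge1$ and $B_j\in\mathcal F$.
\end{lemma}

\begin{proof}
Take $C_0=\sup_{m\ge3}m2^{m/4}/(2^{m/2}-2)$. Since $C_0>2$, the cases
$m=1,2$ hold. Let $m\ge3$ and argue by induction. We may replace
$\omega$ by $\omega+\epsilon\,dt$ on $J$ and let $\epsilon\downarrow0$
at the end. Split $J$ into consecutive intervals $J_-$, $J_+$ of equal
measure. The difference $Z_J-Z_{J_-}-Z_{J_+}$ of the integrals of order
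$m$ equals
\begin{equation*}
  \sum_{j=1}^{m-1}Z_{J_+}(B_m,\dots,B_{j+1})Z_{J_-}(B_j,\dots,B_1).
\end{equation*}
Now split $J_\pm$ in the same way, and so on. After $n$ steps there are
$2^n$ intervals, of length $O(2^{-n})$. Their integrals of order $m$
have sum $O(2^{n-nm})$, which tends to $0$. Hence
\begin{equation*}
  \|Z_J\|\le\sum_{n\ge0}2^n\big(2^{-n-1}\omega(J)\big)^{\frac m2}
  \sum_{j=1}^{m-1}c_jc_{m-j}
  =\frac{\omega(J)^{\frac m2}}{2^{m/2}-2}\sum_{j=1}^{m-1}c_jc_{m-j}.
\end{equation*}
Since $\binom mj\le2^m$, the last sum is at most
$C_0^{m-2}(m!)^{-1/4}m2^{m/4}$.
\end{proof}

The second lemma is the usual transference principle for functions of
bounded quadratic variation (compare \cite{KT}).

\begin{lemma}\label{lem:transfer}
Let $z:J\to\HH$ vanish at some point and satisfy
$\|z(t)-z(s)\|^2\le\omega([s,t])$ for $s<t$. Then
$\|e^{-itH}z(t)\|_{L^p(J;L^q)}\lesssim\omega(J)^{1/2}$ for every
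Strichartz pair.
\end{lemma}

\begin{proof}
Bisect $J$ repeatedly into intervals of equal measure. Let $z_n$ be
obtained by freezing $z$ at the left endpoint of each interval of the
$n$-th generation. Then $z_n\to z$ uniformly. The step function
$z_{n+1}-z_n$ has $2^{n+1}$ steps, with values of norm at most
$(2^{-n}\omega(J))^{1/2}$. Its contribution is therefore
$O(2^{n/p-n/2}\omega(J)^{1/2})$, which is summable. The term $z_0$ is
a constant of norm at most $\omega(J)^{1/2}$.
\end{proof}

Fix a function $\sigma:X\to\{1,-1\}$ such that $\sigma$ commutes with
$H$ and $\sigma\otimes1$ commutes with $G$. For \eqref{eq:css} one has
$\sigma=1$. Let $I=[0,T]$ or $I=[0,\infty)$. We consider the real-linear
problem
\begin{equation}\label{eq:linear}
  i\partial_tu=Hu+\int_XK(t,x,x')\,\sigma(x')\overline{u(t,x')}\,dx'+Vu,
  \qquad K=Gk,\qquad u(0)=f .
\end{equation}
Its coefficients $y=(k,V)$ range over the real Banach space $\YY$
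defined by
\begin{equation*}
  k\in L^2(I;L^2(X^2))\ \text{symmetric in $(x,x')$},\qquad
  V\in L^{\frac32}(I;L^3(X))\ \text{real},
\end{equation*}
with $\|y\|^2=\|k\|^2+\|V\|^2$. We call $y$ \emph{regular} if
$k\in C_c(I;D(G))$ and $V\in C_c(I;L^3\cap L^\infty)$. Regular elements
are dense, and for them \eqref{eq:linear} is a bounded perturbation of
the free equation. A map is called \emph{entire} if it is real analytic
and each of its derivatives is bounded on bounded sets, by constants
which do not depend on $I$.

\begin{theorem}\label{the:linear}
Assume that $G$ is pair smooth and that $(6,3)$ is a Strichartz pair.
Then the solution map $(y,f)\mapsto u=u(y,f)$ of \eqref{eq:linear}
extends by continuity to $\YY\times\HH$, with the following properties.

(i) It is entire with values in $C_b(I;\HH)\cap L^pL^q$, for every
Strichartz pair. If $I=[0,\infty)$, then $e^{itH}u(t)$ converges as
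$t\to\infty$.

(ii) For almost every $t$ one has $u(t)\otimes u(t)\in D(G)$, and
\begin{equation*}
  \Gamma(y,f):=G(u\otimes u)
\end{equation*}
is entire with values in $L^2(I;L^2(X^2))$.

(iii) For every free solution $v=e^{-itH}f'$ one has
$G(v\otimes\sigma u)\in L^2L^2$, and
\begin{equation}\label{eq:weak}
  (u(t),v(t))=(f,f')-i\int_0^t\big[(k,G(v\otimes\sigma u))+(Vu,v)\big]\,ds .
\end{equation}
\end{theorem}

\begin{proof}
Let $y$ be regular. The function $z=e^{itH}u$ solves
$\partial_tz=B_y(t)z$, where $B_y=B_k+B_V$ and
\begin{equation*}
  B_k(t)f=-i\int(e^{itH_2}Gk(t))(\cdot,x')\,\sigma(x')\overline{f(x')}\,dx',
  \qquad B_V(t)=-ie^{itH}V(t)e^{-itH}.
\end{equation*}
We associate with $y$ the control
\begin{equation*}
  d\omega_y=\big(\|k(t)\|^2+
  \|V\|_{L^{3/2}L^3}^{1/2}\|V(t)\|_{L^3}^{3/2}\big)\,dt .
\end{equation*}
It satisfies $\omega_y(I)=\|y\|^2$ and
$\|\mathbf 1_Jy\|^2\le\omega_y(J)$. We claim that, even if $k$ and $k'$
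are not symmetric,
\begin{equation}\label{eq:levels}
  \|Z_J(B_y)\|\lesssim\omega_y(J)^{\frac12},\qquad
  \|Z_J(B_{y'},B_y)\|\lesssim
  \omega_{y'}(J)^{\frac12}\omega_y(J)^{\frac12}.
\end{equation}

The kernel of $Z_J(B_k)$ has $L^2$ norm
$\|\int_Je^{itH_2}Gk\,dt\|$, which is bounded by the dual of
\eqref{eq:two}. The bound for $Z_J(B_V)$ follows from H\"older's
inequality and the $L^6L^3$ estimate. This proves the first inequality.

For the second, consider first the product of two terms $B_k$. Writing
out the kernels we find
\begin{equation*}
  (B_{k'}(t)B_k(s)f,f')
  =(G_{13}\kappa'(t),e^{-i(t-s)H_3}G_{12}\kappa(s)),
\end{equation*}
where, as functions of $(x,x',x'')\in X^3$,
\begin{equation*}
  \kappa(s)=k(s,x,x')\,(e^{-isH}f')(x''),\qquad
  \kappa'(t)=\sigma(x)\,k'(t,x'',x)\,(e^{-itH}\sigma f)(x').
\end{equation*}
Thus \eqref{eq:threet}, applied to $\mathbf 1_J\kappa$ and
$\mathbf 1_J\kappa'$, gives the required bound. Next, we have
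\begin{equation*}
  (Z_J(B_{V'},B_y)f,f')=-i\int_J(V'e^{-itH}\zeta(t),e^{-itH}f')\,dt,
  \qquad \zeta(t)=Z_{J\cap[0,t]}(B_y)f .
\end{equation*}
By the first inequality, Lemma \ref{lem:transfer} applies to $\zeta$
with the pair $(6,3)$, and this term is bounded as claimed. The term
$Z_J(B_{y'},B_V)$ is treated in the same way, with
$\zeta(s)=Z_{J\cap[s,\infty)}(B_{y'})^{\mathsf T}f'$. Here the transpose
is taken with respect to $\Re(\cdot,\cdot)$. This proves
\eqref{eq:levels}.

(i) We have $z=f+\sum_{m\ge1}z_m$, where
$z_m(t)=Z_{[0,t]}(B_y,\dots,B_y)f$ has $m$ factors. Split $[0,t]$ at a
point $s$ and apply Lemma \ref{lem:lyons} on both pieces. We obtain
\begin{equation*}
  \|z_m(t)-z_m(s)\|\le
  C^m(m!)^{-\frac14}\|y\|^{m-1}\|f\|\;\omega_y([s,t])^{\frac12}.
\end{equation*}
By Lemma \ref{lem:transfer}, the norm of $e^{-itH}z_m$ in
$L^\infty\HH\cap L^pL^q$ is at most $C^m(m!)^{-1/4}\|y\|^m\|f\|$. This
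term is real-linear in $f$ and is a homogeneous polynomial of degree $m$
in $y$. Polarization costs at most a factor $e^m$. Hence each term
extends to $\YY\times\HH$ and the series is entire. For regular $y$ the
function $z$ is eventually constant. In general $z$ is a uniform limit
of such functions, so it has a limit at infinity.

(ii) Let $z_+(y,f)$ be the value of $z$ at the right end of $I$. It is
an entire function. Let $y$ and $(k',0)$ be regular elements of $\YY$,
and let $\dot u$, $\dot z_+$ be the derivatives in the direction
$(k',0)$. Since $K$ is symmetric and $V$ is real, the equations for $u$
and $\dot u$ give
\begin{equation*}
  \frac d{dt}\Im(\dot u,\sigma u)=-\Re(Gk',\sigma u\otimes\sigma u).
\end{equation*}
Therefore
\begin{equation}\label{eq:sympl}
  \Re\int_I(Gk',\sigma u\otimes\sigma u)\,dt=-\Im(\dot z_+,\sigma z_+).
\end{equation}
By continuity this holds for all $y\in\YY$. The right side is a bounded
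real-linear functional of the symmetric function $k'\in L^2L^2$, and it
is entire in $(y,f)$. So it equals
$\Re\int_I(k',(\sigma\otimes\sigma)\Gamma)\,dt$ for an entire function
$\Gamma(y,f)$ with symmetric values. Since $G$ is selfadjoint and
commutes with $\sigma\otimes\sigma$, identity \eqref{eq:sympl} says that
$u\otimes u\in D(G)$ almost everywhere and $G(u\otimes u)=\Gamma$.

(iii) Let $y$ and $k'$ be regular, with $\|k'\|=1$ and $k'$ not
necessarily symmetric. For compact $J=[0,t]$,
\begin{equation*}
  -i\int_J(Gk',v\otimes\sigma u)\,ds
  =\sum_{m\ge0}(Z_J(B_{k'},B_y,\dots,B_y)f,f'),
\end{equation*}
with $m$ factors $B_y$. Apply Lemma \ref{lem:lyons} with the control
$C(\omega_y+\omega_{(k',0)})$. It shows that $G(v\otimes\sigma u)$ is
bounded in $L^2L^2$ in terms of $\|y\|$, $\|f\|$ and $\|f'\|$. If regular
$y_n$ converge to $y$, the functions $G(v\otimes\sigma u_n)$ thus
converge weakly to $G(v\otimes\sigma u)$. Since $k_n\to k$ strongly, we
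can pass to the limit in \eqref{eq:weak}.
\end{proof}

By continuity, the extended solutions are causal, and their propagators
compose on consecutive intervals. To solve a cubic equation it is now
enough to find $k$.

\begin{corollary}
Under the same assumptions, let $S$ be a bounded operator on the
symmetric functions in $L^2(X^2)$. For small $f\in\HH$ there is a global
solution of \eqref{eq:weak} with $V=0$ and $k=SG(u\otimes u)$. It
depends analytically on $f$, satisfies the Strichartz estimates and
scatters.
\end{corollary}

\begin{proof}
The map $k\mapsto S\Gamma((k,0),f)$ is entire and quadratic in $f$. For
small $f$ it is a contraction of the unit ball.
\end{proof}

\section{Applications}\label{sec:applications}

From now on $X=\R^2\times\{1,\dots,N\}$, so that
$\HH=L^2(\R^2;\mathbb C^N)$. We take $H=-\Delta$, and $\sigma$ is a
diagonal matrix with entries $\sigma_l=\pm1$. All admissible pairs are
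Strichartz pairs. We write $P=-i\nabla$. For two points $x,x'\in\R^2$
let
\begin{equation*}
  r=\frac{x-x'}{\sqrt2},\qquad L=r^\perp\cdot P_r,\qquad
  G=|r|^{-1}|L|^{\frac12},\qquad S=-\frac1{2\pi}\operatorname{sgn}L .
\end{equation*}
These operators act on the space variables only. They commute with each
other and with the exchange of $x$ and $x'$. Since $L$ has integer
spectrum, $\|G\Psi\|\le\|\nabla_r\Psi\|$.

\subsection{The Aharonov--Bohm interaction}

We begin with estimates on the half line $R>0$. For $\nu=1,2,\dots$ and
$z\notin\R$ let
\begin{equation*}
  h_\nu=-\partial_R^2+\frac{\nu^2-\frac14}{R^2},\qquad
  M_\nu=R^{-1}(h_\nu-z)^{-1}R^{-1}.
\end{equation*}
The form domain of $h_\nu$ is $H^1_0(0,\infty)$, and $M_\nu$ is bounded
by Hardy's inequality.

\begin{lemma}\label{lem:radial}
For $\eta\in L^2(0,\infty)$ we have, with $C$ independent of $\nu$ and
$z$,
\begin{gather}
  \int_\R\|R^{-1}e^{-ith_\nu}\eta\|^2dt=\frac\pi{2\nu}\|\eta\|^2,
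  \label{eq:exact}\\
  \|M_\nu\|\le\frac C\nu,\qquad
  \sum_{\nu\ge1}\nu^2\|M_\nu\eta\|^2\le C\|\eta\|^2 .\label{eq:square}
\end{gather}
\end{lemma}

\begin{proof}
Let $\hat\eta(\rho)=\int\sqrt{R\rho}\,J_\nu(R\rho)\eta(R)\,dR$ be the
Hankel transform. It is unitary, and it exchanges $h_\nu$ with
multiplication by the square of the variable. Identity \eqref{eq:exact}
follows from Plancherel's theorem in $t$ and from
$\int_0^\infty J_\nu(R)^2\,dR/R=1/(2\nu)$.

For $\eta\in C_c^\infty(0,\infty)$ write
$\hat\eta(\rho)=\rho^{1/2}b(\log\rho)$. Let $z=e^{2\zeta}$ with
$0<|\Im\zeta|<\pi/2$. Then
\begin{equation*}
  \|R\eta\|^2=\int_\R(|b'|^2+\nu^2|b|^2)\,ds,\qquad
  ((h_\nu-z)^{-1}\eta,\eta)=\int_\R\frac{|b(s)|^2}{1-e^{-2(s-\zeta)}}\,ds .
\end{equation*}
The last kernel differs from $\frac12(s-\zeta)^{-1}$ by a uniformly
bounded function. The Fourier transform of $(s-\zeta)^{-1}$ is also
uniformly bounded. So, with $\mathcal Fb$ the Fourier transform of $b$,
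the last integral is at most
\begin{equation*}
  C\|b\|_{L^2}^2+C\|\mathcal Fb\|_{L^1}^2\le C\nu^{-1}\|R\eta\|^2 .
\end{equation*}
By polarization, $\|M_\nu\|\le C/\nu$.

For the sum we may assume $\Im z>0$, by complex conjugation. Then
$M=M_1$ satisfies $\Im M\ge0$. Let $\mu_\nu=\nu^2-1-i\nu$. Since
$\Im\mu_\nu^{-1}>0$, the operator $N_\nu=M(1+\mu_\nu M)^{-1}$ is well
defined. The resolvent identity $M_\nu(1+(\nu^2-1)M)=M$ gives
\begin{equation*}
  M_\nu=(1-i\nu M_\nu)N_\nu,\qquad\text{hence}\qquad
  \|M_\nu\eta\|\le C\|N_\nu\eta\|.
\end{equation*}
By the Sz.-Nagy dilation theorem \cite{SF}, the contraction semigroup
$e^{itM}$, $t\ge0$, is the compression of a unitary group
$e^{it\widetilde M}$ on a larger Hilbert space. Taking Laplace
transforms, we see that $N_\nu$ is the compression of
$\widetilde M(1+\mu_\nu\widetilde M)^{-1}$. For real $\lambda\ne0$ and
$c=1-\lambda^{-1}$,
\begin{equation*}
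  \sum_\nu\nu^2\Big|\frac\lambda{1+\mu_\nu\lambda}\Big|^2
  =\sum_\nu\frac1{1+(\nu-c/\nu)^2}
  \le\sum_\nu\frac1{1+(\nu-\sqrt{c_+})^2}\le C .
\end{equation*}
The spectral theorem for $\widetilde M$ concludes the proof.
\end{proof}

\begin{theorem}\label{the:AB}
The operator $G$ is pair smooth.
\end{theorem}

\begin{proof}
On the subspace $L=m\ne0$, the operator $-\Delta_r$ is unitarily
equivalent to $h_{|m|}$. The remaining variables only contribute a
commuting unitary factor. Thus \eqref{eq:exact} gives
\begin{equation}\label{eq:sharp}
  \|Ge^{it\Delta}\Psi\|_{L^2L^2}^2\le\frac\pi2\|\Psi\|^2
\end{equation}
on $\R^2_r\times\R^d$ for any $d$. In particular \eqref{eq:two} holds.

To prove \eqref{eq:three}, we take the Fourier transform in the center
of mass of the three points, which shifts $z$ by a real number. We are
left with $-\Delta$ on the space $\R^4$ of relative positions. There
$G_{12}$ and $G_{13}$ are conjugate by an orthogonal map. They are
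singular on the planes $\{x=x'\}$ and $\{x=x''\}$ respectively, and these
planes meet only at the origin.

Let $R$ be the radial variable in $\R^4$. The operator
$\Lambda=(1-\Delta_{\Sp^3})^{1/2}$ has eigenvalues $\nu=1,2,\dots$, with
eigenprojections $\Pi_\nu$. After conjugation by $R^{3/2}$,
\begin{equation*}
  -\Delta=\sum_\nu h_\nu\otimes\Pi_\nu,\qquad
  G_{12}=R^{-1}\otimes\gamma,
\end{equation*}
where $\gamma=(R/|r|)|L|^{1/2}$ acts on $\Sp^3$. Apply \eqref{eq:sharp}
to $\eta\otimes Y$ with $Y=\Pi_\nu Y$, and compare with
\eqref{eq:exact}. We obtain
\begin{equation*}
  \|\gamma\Pi_\nu\|^2\le\nu .
\end{equation*}
Set $G_0=R^{-1}\Lambda^{1/2}$ and
\begin{equation*}
  \Psi=(-\Delta-z)^{-1}G_{12}\kappa,\qquad
  \Psi'=(-\Delta-\bar z)^{-1}G_{13}\kappa' .
\end{equation*}
Both functions are in $H^2(\R^4)$. By orthogonality and
\eqref{eq:square},
\begin{equation}\label{eq:G0}
  \|G_0\Psi\|^2=\sum_\nu\nu\|(M_\nu\otimes\Pi_\nu\gamma)\kappa\|^2
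  \le\sum_\nu\nu^2\|(M_\nu\otimes1)\kappa\|^2\le C\|\kappa\|^2 .
\end{equation}
In the same way $\|G_0\Psi'\|\le C\|\kappa'\|$.

Choose a real function $\chi$, homogeneous of degree $0$ and smooth on
$\Sp^3$, equal to $0$ near $\{x=x'\}$ and to $1$ near $\{x=x''\}$. By
Hardy's inequality it is a multiplier of $H^1(\R^4)$. Smooth functions
are multipliers of $H^{1/2}(\Sp^3)$, and $|L|\le\Lambda$. Hence
\begin{equation*}
  \|G_{12}\chi\Psi'\|\lesssim\|G_0\Psi'\|,\qquad
  \|G_{13}(1-\chi)\Psi\|\lesssim\|G_0\Psi\|.
\end{equation*}
Now write $\Psi=(1-\chi)\Psi+\chi\Psi$ and use the equations for $\Psi$
and $\Psi'$:
\begin{equation*}
  (\Psi,G_{13}\kappa')=(G_{13}(1-\chi)\Psi,\kappa')
  +(\kappa,G_{12}\chi\Psi')
  +\int\nabla\chi\cdot
  (\Psi\nabla\overline{\Psi'}-\overline{\Psi'}\nabla\Psi).
\end{equation*}
The operator $\nabla\chi\cdot\nabla$ is $R^{-2}$ times a smooth vector
field on $\Sp^3$, and such a field maps $H^{1/2}(\Sp^3)$ to
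$H^{-1/2}(\Sp^3)$. So the integral is at most
$C\|G_0\Psi\|\|G_0\Psi'\|$. By \eqref{eq:G0} all three terms are
$O(\|\kappa\|\|\kappa'\|)$.
\end{proof}

We next relate $G$ to magnetic potentials. Since
$a(x-x')\cdot(P_x-P_{x'})=L/(2\pi|r|^2)$, for $f_1,\dots,f_4\in H^1$ we
have
\begin{multline}\label{eq:null}
  (SG(f_1\otimes f_2),G(f_3\otimes f_4))\\
  =-\iint a(x-x')\cdot(P_x-P_{x'})[f_1(x)f_2(x')]\,
  \overline{f_3(x)f_4(x')}\,dx\,dx',
\end{multline}
summed over the components. Indeed, this is clear if both sides are
restricted to $|r|>\epsilon$, and the right side converges absolutely by
the Hardy--Littlewood--Sobolev (HLS) inequality. Define
\begin{gather*}
  \rho[u]=\sum_l\sigma_l|u_l|^2,\qquad
  j[u]=\sum_l\sigma_l\Im(\bar u_l\nabla u_l),\\
  A[u]=-\tfrac12a*\rho[u],\qquad Q_u=2A[u]\cdot P+a*j[u].
\end{gather*}
Since $\operatorname{div}a=0$, convolution with $a$ annihilates
gradients, and $Q_u$ is symmetric. From \eqref{eq:null} we get
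\begin{equation}\label{eq:Q}
  (SG(w\otimes u),G(w'\otimes\sigma u))=(Q_uw,w'),\qquad u,w,w'\in H^1 .
\end{equation}

\subsection{Large magnetic potentials}\label{sub:large}

Let $I=[0,T]$. We shall have to solve $k=S\Gamma(y,f)$, so we study the
linearization at $y=0$,
\begin{equation*}
  \LL_f=S\,\partial_k\Gamma(0,f).
\end{equation*}
With $v=e^{-itH}f$, it is given for regular $k$ by
\begin{equation}\label{eq:Lf}
  \begin{gathered}
  \LL_fk=SG(w\otimes v+v\otimes w),\\
  i\partial_tw=Hw+\int(Gk)(\cdot,x')\,\sigma\overline{v(x')}\,dx',
  \qquad w(0)=0 .
  \end{gathered}
\end{equation}
This operator need not be small on short intervals, because a fast wave
crosses the magnetic field in a short time. We invert $1-\LL_f$ by means
of a positive commutator.

\begin{lemma}\label{lem:F}
There is a selfadjoint operator $F$ on $L^2(\R^2_r)$, with
$\|F\|\le\pi/2$, such that $i[-\Delta,F]\ge cG^2$ as forms on $H^2$, with
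$c>0$, and such that the operators $P_j[r_l,F]$ are bounded.
\end{lemma}

\begin{proof}
Write the Fourier variable as $e^s(\cos\vartheta,\sin\vartheta)$, and
identify $\psi$ with $e^s\hat\psi\in L^2(\R\times\Sp^1)$. Let
$\alpha=-i\partial_s$ and $m=-i\partial_\vartheta$. Then
\begin{equation*}
  -\Delta=e^{2s},\qquad L=m,\qquad
  r_1\pm ir_2=e^{-s\pm i\vartheta}\ell_\pm(\alpha,m),
\end{equation*}
where $\ell_\pm$ are affine functions. We may compute on
$C_c^\infty(\R\times\Sp^1)$, since $C_c^\infty(\R^2\setminus0)$ is dense
in $H^1(\R^2)$, also with polynomial weights. Take
\begin{equation*}
  F=F(\alpha,m)=-\arctan\frac\alpha{|m|+2}.
\end{equation*}
This function is holomorphic and bounded for $|\Im\alpha|\le\frac32$,
and $e^{\pm s}F(\alpha,m)e^{\mp s}=F(\alpha\pm i,m)$. Therefore
\begin{equation*}
  i[e^{2s},F]=e^s\,\frac12
  \log\frac{\alpha^2+(|m|+3)^2}{\alpha^2+(|m|+1)^2}\;e^s
  \ge e^s\frac{2(|m|+2)}{\alpha^2+(|m|+3)^2}\,e^s .
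\end{equation*}
On the other hand
$\||r|\psi\|=\|(\alpha^2+m^2)^{1/2}e^{-s}\psi\|$. By duality,
$G^2\le e^s|m|(\alpha^2+m^2)^{-1}e^s$ on the modes $m\ne0$. This proves
the inequality. Finally,
\begin{equation*}
  e^s[r_1\pm ir_2,F]=e^{\pm i\vartheta}
  \big(F(\alpha,m)-F(\alpha+i,m\pm1)\big)\ell_\pm(\alpha,m),
\end{equation*}
and the difference in parentheses is $O((1+|\alpha|+|m|)^{-1})$.
\end{proof}

\begin{theorem}\label{the:invert}
For each $M>0$ there is a constant $C_M$ with the following property.
If $\|f\|\le M$, there is $T_f>0$ such that $1-\LL_f$ is invertible on
$[0,T]$ for all $T\le T_f$, and $\|(1-\LL_f)^{-1}\|\le C_M$.
\end{theorem}

\begin{proof}
By Theorem \ref{the:linear}, $\LL_f$ is Lipschitz in $f$ on bounded sets,
uniformly in $T$. Since $C_M$ depends only on $M$, it is enough to treat
Schwartz functions $f$. Then $v(t)$ is bounded in the Schwartz class for
$0\le t\le1$. Constants $C_f$ may depend on these bounds.

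We use the following standard facts (see \cite{Be}, \cite{Ku}). Let
$\mathrm{Op}^\mu$ be the class of pseudodifferential operators whose
symbol, and all its derivatives, are $O((1+|\xi|)^\mu)$. An operator is
in $\mathrm{Op}^0$ if and only if it is bounded on $L^2$ together with all
its iterated commutators with $x$ and $P$. Orders add under composition.
Let $\Sigma^\mu$ be the class of $B\in\mathrm{Op}^\mu$ with
$[x,B]\in\mathrm{Op}^{\mu-1}$. For scalar operators, the composition
formula with first order remainder gives
\begin{equation}\label{eq:calculus}
  [\Sigma^0,\Sigma^1]\subset\mathrm{Op}^0 .
\end{equation}

Given a bounded operator $B$ in the variable $r$ and Schwartz functions
$v_1,v_2$, define the scalar operator $B_{v_1,v_2}$ by
\begin{equation*}
  (B_{v_1,v_2}w,w')=(B(w\otimes v_1),w'\otimes v_2).
\end{equation*}
Since $B$ commutes with $x+x'$ and with $P_x+P_{x'}$, we have
\begin{equation*}
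  [x,B_{v_1,v_2}]=B_{xv_1,v_2}-B_{v_1,xv_2},\qquad
  [P,B_{v_1,v_2}]=B_{Pv_1,v_2}-B_{v_1,Pv_2}.
\end{equation*}
Hence $B_{v_1,v_2}\in\mathrm{Op}^0$. Now take $B=F$. From
$P_x=\sqrt2P_r+P_{x'}$ and $[x,F]=[r,F]/\sqrt2$ we get
\begin{equation*}
  P_j[x_l,F_{v_1,v_2}]=(P_j[r_l,F])_{v_1,v_2}+[x_l,F_{v_1,P_jv_2}].
\end{equation*}
By Lemma \ref{lem:F} this is in $\mathrm{Op}^0$. Thus
$F_{v_1,v_2}\in\Sigma^0$. Set
\begin{equation*}
  F_v=F_{v(t),v(t)},\qquad W=\partial_tF_v+i[H,F_v].
\end{equation*}
Since $[H,F_v]=P\cdot[P,F_v]+[P,F_v]\cdot P$, we have $W\in\Sigma^1$.
Clearly $Q_v\in\Sigma^1$. By \eqref{eq:calculus},
\begin{equation}\label{eq:comm}
  \|[W,F_v]\|+\|[Q_v,F_v]\|\le C_f .
\end{equation}
Because $v$ is a free solution,
\begin{equation}\label{eq:Wpos}
  (Ww,w)=(i[H_2,F](w\otimes v),w\otimes v)\ge c\|G(w\otimes v)\|^2 .
\end{equation}

Let $b=\pi M^2+1$, so that $\|F_v\|\le b/2$, and let
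$E=(b^2-F_v^2)^{1/2}$. Expanding $E$ in a power series, we see that
$[W,E]$ and $[P,E]$ are bounded by $C_f$. Since $W\ge0$ and
\begin{equation*}
  F_vWF_v+EWE=b^2W+F_v[W,F_v]+E[W,E],
\end{equation*}
we deduce that
\begin{equation}\label{eq:FWF}
  (WF_vw,F_vw)\le b^2(Ww,w)+C_f\|w\|^2,\qquad w\in H^1 .
\end{equation}

By the method of continuity, it suffices to prove
$\|k\|\le C_M\|k_0\|$, where $k_0=k-\theta\LL_fk$ and $0\le\theta\le1$.
By density we may take $k$ smooth, with compact support away from
$r=0$. Then $Gk$ has the same properties, and the function $w$ in
\eqref{eq:Lf} is smooth in $t$ with values in the Schwartz class. Insert
$k=\theta\LL_fk+k_0$ in its equation. By \eqref{eq:null} and
\eqref{eq:Q}, for $w'\in H^1$,
\begin{equation}\label{eq:w}
  (i\partial_tw-Hw-\theta Q_vw,w')
  =\theta(R_vw,w')+(k_0,G(w'\otimes\sigma v)).
\end{equation}
Here $R_v$ comes from the term $v\otimes w$. After an integration by
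parts it is
\begin{equation*}
  R_vw=-\sum_l\sigma_l\Big[\big(a*(w_l\bar v_l)\big)\cdot Pv
  +\big(a*(w_lP\bar v_l)\big)v\Big].
\end{equation*}
Convolution with $a$ maps $L^{4/3}$ to $L^4$, so $\|R_v\|\le C_f$.

Let $m_1=\sup_I\|w\|$ and $m_2^2=\int_I(Ww,w)\,dt$. Take $w'=w$ in
\eqref{eq:w}, integrate the imaginary part and use \eqref{eq:Wpos}:
\begin{equation*}
  m_1^2\le C_fTm_1^2+C\|k_0\|m_2 .
\end{equation*}
Next take $w'=F_vw$. By \eqref{eq:comm} we obtain
\begin{equation*}
  \Big|\frac d{dt}(F_vw,w)-(Ww,w)\Big|
  \le C_f\|w\|^2+2\|k_0(t)\|\,\|G(F_vw\otimes v)\| .
\end{equation*}
Integrating, and using \eqref{eq:Wpos} and \eqref{eq:FWF}, we find
\begin{equation*}
  m_2^2\le(b+C_fT)m_1^2+C\|k_0\|\big(bm_2+(C_fT)^{\frac12}m_1\big).
\end{equation*}
If $C_fT\le\frac12$, the two inequalities give $m_2\le Cb\|k_0\|$, with
$C$ independent of $f$. Finally
$\|k\|\le\|k_0\|+\|\LL_fk\|\le\|k_0\|+Cm_2$.
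\end{proof}

\subsection{The Chern--Simons--Schr\"odinger system}

We consider the system
\begin{equation}\label{eq:system}
  \begin{gathered}
  i\partial_tu_l=-(\nabla+iA)^2u_l+A_0u_l-g|u_l|^2u_l,
  \qquad l=1,\dots,N,\\
  A=A[u],\qquad A_0=a*\big(j[u]+A\rho[u]\big).
  \end{gathered}
\end{equation}
For $N=1$ and $\sigma=1$ this is \eqref{eq:css}. It can be written as
\begin{equation}\label{eq:short}
  i\partial_tu=Hu+Q_uu+\VV[u]u,\qquad
  \VV[u]_l=|A|^2+a*(A\rho[u])-g|u_l|^2 .
\end{equation}
By HLS, convolution with $a$ maps $L^{3/2}$ to $L^6$ and $L^{6/5}$ to
$L^3$. So $\VV$ is a bounded polynomial map from $L^6L^3\cap L^3L^6$ to
$L^{3/2}L^3$, and
\begin{equation}\label{eq:V}
  \|\VV[u]\|_{L^{3/2}L^3}\lesssim
  \|u\|_{L^6L^3}^4+|g|\,\|u\|_{L^3L^6}^2 .
\end{equation}

\begin{theorem}\label{the:system}
Parts (i) and (ii) of Theorem \ref{the:main} hold for
\eqref{eq:system}. If $f\in\UU\cap H^m$ for an integer $m\ge0$, the
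solution is continuous in $H^m$. Every solution given by the theorem
satisfies $G(u\otimes u)\in L^2L^2$ and \eqref{eq:weak}, with
\begin{equation}\label{eq:yu}
  (k,V)=\big(SG(u\otimes u),\VV[u]\big).
\end{equation}
\end{theorem}

\begin{proof}
The system is invariant under $u(t,x_1,x_2)\mapsto\bar u(-t,x_1,-x_2)$,
so we consider $t\ge0$ only. We look for a fixed point in $\YY$ of
\begin{equation*}
  \NN(y,f)=\big(S\Gamma(y,f),\,\VV[u(y,f)]\big).
\end{equation*}
This map is entire, by Theorems \ref{the:linear} and \ref{the:AB} and by
\eqref{eq:V}. Below, $C_M$ denotes constants which depend on $g$ and on a
bound $M$ for $\|u_0\|$, but not on $T$.

Let $v=e^{-itH}u_0$. As $T\to0$, the norms of $G(v\otimes v)$ in
$L^2L^2$ and of $v$ in $L^6L^3\cap L^3L^6$ tend to $0$. Hence
$\NN(0,u_0)\to0$, and $\mathcal D=\partial_y\NN(0,u_0)$ has the block
form
\begin{equation*}
  \mathcal D=\begin{pmatrix}\LL_{u_0}&O(C_M)\\o(1)&o(1)\end{pmatrix}.
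\end{equation*}
By Theorem \ref{the:invert}, $\|(1-\mathcal D)^{-1}\|\le C_M$ for small
$T$. The fixed points of $\NN(\cdot,f)$ are those of
\begin{equation*}
  y\mapsto(1-\mathcal D)^{-1}\big(\NN(y,f)-\mathcal Dy\big).
\end{equation*}
For $\|y\|\le1$ and $\|f-u_0\|\le1$, this map has derivative of norm at
most $C_M(\|y\|+\|f-u_0\|)$. Its value at $y=0$ has norm at most
$C_M(\|\NN(0,u_0)\|+\|f-u_0\|)$. Choose $\delta$ small in terms of $C_M$.
Then choose $T$ and the radius of $\UU$ small enough. For $f\in\UU$ we
obtain a contraction of the ball $\|y\|\le\delta$. Its fixed point $y(f)$
is Lipschitz in $f$, and analytic by the implicit function theorem. Set
\begin{equation*}
  \Phi(f)=u(y(f),f).
\end{equation*}
By Theorem \ref{the:linear}, $\Phi$ is Lipschitz and analytic in the
stated spaces, and \eqref{eq:weak} holds with \eqref{eq:yu}.

If $u_0=0$, then $\NN(0,u_0)=0$ and $\mathcal D=0$, and the argument
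works on $I=[0,\infty)$. The Strichartz estimates and scattering then
follow from Theorem \ref{the:linear}(i).

The map $\NN$ commutes with the translations $\tau_h$, $h\in\R^2$, and
these preserve the ball $\|y\|\le\delta$. So
$\tau_h\Phi(f)=\Phi(\tau_hf)$ for small $h$. If $f\in H^m$, the right
side is a $C^m$ function of $h$ with values in $C(I;L^2)$. Therefore
$\Phi(f)\in C(I;H^m)$. For $m=2$, identities \eqref{eq:weak} and
\eqref{eq:Q} show that $\Phi(f)$ solves \eqref{eq:short}.

It remains to recall why $H^2$ solutions are unique. Let $u,u'$ be two of
them and $w=u-u'$. Since $a*$ annihilates gradients,
\begin{equation*}
  a*(j[u]-j[u'])=a*\sum_l\sigma_l\Im\big(\bar w_l\nabla(u_l+u_l')\big).
\end{equation*}
By this identity and HLS, the differences of the coefficients $A$,
$|A|^2$ and $A_0$ are $O(\|w\|_{L^2})$ in $L^4$. Also $u'$ and
$\nabla u'$ are bounded in $L^4$, and $u,u'$ are bounded functions.
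The operator $-(\nabla+iA)^2+A_0$ is symmetric. Hence
$\frac d{dt}\|w\|^2\lesssim\|w\|^2$, and $w=0$ if $w(0)=0$.
\end{proof}

Call $u\in C(J;L^2)$ an \emph{$L^2$ solution} if, locally in time, it is
a uniform limit in $L^2$ of $H^2$ solutions. By Theorem
\ref{the:system}, each $u_0\in L^2$ gives a unique maximal $L^2$ solution
on an interval $[0,T_+)$. Its $L^2$ norm is conserved, as is that of
$H^2$ solutions. On a compact subinterval the orbit is covered by
finitely many balls $\UU$. So near $u_0$ the flow is a finite
composition of the analytic maps $\Phi$.

\begin{corollary}\label{cor:cont}
If $u\in L^3L^6$ and $G(u\otimes u)\in L^2L^2$ on $[0,T_+)$, then
$T_+=\infty$. In this case $u\in L^pL^q$ for all admissible pairs, and
$u$ scatters.
\end{corollary}

\begin{proof}
By conservation of the $L^2$ norm and interpolation, $u\in L^6L^3$. So
the pair $y$ defined by \eqref{eq:yu} belongs to $\YY$ on the whole
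interval. Composing the local propagators, we have $u=u(y,u_0)$. By
Theorem \ref{the:linear}, $u\in L^pL^q$ and $e^{itH}u(t)$ converges as
$t\to T_+$. If $T_+$ were finite, Theorem \ref{the:system} applied at
the limit $u(T_+)$ would extend the solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:main}]
Only (iii) remains. Let $N=1$, $\sigma=1$, $D=\nabla+iA[\psi]$ and
\begin{equation*}
  E[\psi]=\frac12\|D\psi\|_{L^2}^2-\frac g4\|\psi\|_{L^4}^4 .
\end{equation*}
The magnetic field is $-\frac12|\psi|^2$, so
$\|D\psi\|^2=\|(D_1+iD_2)\psi\|^2+\frac12\|\psi\|_{L^4}^4$. Hence
$E[\psi]\ge\frac12(1-g_+)\|D\psi\|^2$. By the HLS, Gagliardo--Nirenberg
and diamagnetic inequalities,
$\|A\psi\|\lesssim\|\psi\|_{L^3}^3\lesssim\|\psi\|^2\|D\psi\|$. For $g<1$
we conclude that
\begin{equation}\label{eq:coercive}
  \|\nabla\psi\|^2\lesssim(1+\|\psi\|^2)^2E[\psi].
\end{equation}

Fix $T'<T_+$. Approximate $u_0$ by Schwartz functions $f$ in the norm
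$\|(1+|x|)\cdot\|_{L^2}$. The corresponding solutions exist on $[0,T']$
and converge to $u$. They take values in the Schwartz class. Indeed, the
flow is smooth and commutes with translations and Galilean boosts, so we
can differentiate with respect to these symmetries as above. For such a
solution $u^f$, energy conservation and the virial identity
$\partial_t^2\|xu^f\|^2=16E$ (see \cite{JP}, \cite{BBS}) give
\begin{equation*}
  E[\psi(t)]=\frac{\|xf\|^2}{8t^2},\qquad
  \psi(t)=e^{-i|x|^2/4t}u^f(t).
\end{equation*}
By \eqref{eq:coercive}, $\|\nabla\psi(t)\|\lesssim t^{-1}$. The function
$|x|^2+|x'|^2$ commutes with $G$. Therefore
\begin{equation*}
  \|G(u^f\otimes u^f)\|^2+\|u^f\|_{L^6}^3
  =\|G(\psi\otimes\psi)\|^2+\|\psi\|_{L^6}^3\lesssim t^{-2}.
\end{equation*}
The constant depends only on $g$ and $\|(1+|x|)f\|$. So the same bound
holds for $u$ on $(0,T_+)$. Near $t=0$ the two norms of Corollary
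\ref{cor:cont} are finite by Theorem \ref{the:system}, and the Corollary
applies. Negative times follow by symmetry.
\end{proof}

\subsection{Schr\"odinger maps}

Smooth data for \eqref{eq:sm} have a unique smooth solution, which can
be continued as long as the norms $\|\nabla\phi\|_{H^m}$ remain bounded
\cite{SSB}, \cite{McG}. We first recall how such a solution gives a
solution of \eqref{eq:system}. This Chern--Simons formulation goes back
to \cite{MPS}; see also \cite{Sm}.

Choose a smooth unit vector field $e\perp\phi$. For $\alpha=t,1,2$ set
\begin{equation*}
  \psi_\alpha=\partial_\alpha\phi\cdot(e+i\,\phi\times e),\qquad
  A_\alpha=\partial_\alpha e\cdot(\phi\times e),\qquad
  D_\alpha=\partial_\alpha+iA_\alpha .
\end{equation*}
As in \cite{BIKT}, one has
\begin{gather*}
  D_\alpha\psi_\beta=D_\beta\psi_\alpha,\qquad
  \psi_t=i(D_1\psi_1+D_2\psi_2),\\
  F_{\alpha\beta}:=\partial_\alpha A_\beta-\partial_\beta A_\alpha
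  =\Im(\psi_\alpha\bar\psi_\beta).
\end{gather*}
Let $u_\pm=(\psi_1\pm i\psi_2)/\sqrt2$ and $D_\pm=D_1\pm iD_2$. Then
$|u|=|\nabla\phi|$ and $\psi_t=i\sqrt2D_\mp u_\pm$. It follows that
\begin{gather*}
  D_tu_\pm=i(D_1^2+D_2^2\pm F_{12})u_\pm,\qquad
  F_{12}=\tfrac12(|u_+|^2-|u_-|^2),\\
  F_{t1}+iF_{t2}=\bar u_-D_+u_-+u_+\overline{D_-u_+}
  =\tfrac12(\partial_1+i\partial_2)|u|^2+i(J_1+iJ_2),
\end{gather*}
where $J_l=\Im(\bar u_-D_lu_-)-\Im(\bar u_+D_lu_+)$. We rotate $e$ so that
$(A_1,A_2)=a*F_{12}$. This determines $e$ up to a rotation which depends
only on $t$. Now $A_t$ and $a*J-\frac12|u|^2$ have the same gradient, and
we use the remaining freedom to make them equal. Then $u=(u_-,u_+)$
solves \eqref{eq:system} with
\begin{equation*}
  N=2,\qquad\sigma=\operatorname{diag}(1,-1),\qquad g=1 .
\end{equation*}
We call $u$ the \emph{field} of $\phi$. It is defined up to a constant
phase.

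\begin{proof}[Proof of Theorem \ref{the:maps}]
The frame $O=(\phi,e,\phi\times e)\in SO(3)$ satisfies
\begin{equation}\label{eq:frame}
  \partial_lO=O\,\mathcal M_l(u),\qquad l=1,2,
\end{equation}
where $\mathcal M_l$ is an antisymmetric matrix, linear in
$(\psi_l,A_l)$. The map $u\mapsto\mathcal M(u)$ is continuous from $L^2$
to $L^{3/2}_{\mathrm{loc}}$, and bounded on bounded sets. So the frames
of a sequence of smooth maps with bounded energy have a subsequence
which converges almost everywhere. Along it, $u^n$ converges in $L^2$ if
and only if $\nabla\phi^n$ does, and then \eqref{eq:frame} passes to the
limit. By \eqref{eq:frame}, bounds for all the norms $\|u\|_{H^m}$ are
equivalent to bounds for all the norms $\|\nabla\phi\|_{H^m}$.

Suppose that smooth maps converge in $\EE$. Two limits $e,e'$ of their
frames have the same connection $a*F_{12}$. Hence the function
$e'\cdot(e+i\,\phi\times e)$ has zero gradient. It follows that the
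fields converge in $L^2$ after multiplication by constant phases. The
limit depends, up to a phase, only on the limit map.

Let $u_0$ be the field associated in this way with $\phi_0$. Take $T$
and $\UU$ from Theorem \ref{the:system}. Since \eqref{eq:system} is
invariant under constant phases, its conclusions hold on every rotation
of $\UU$. If $\mathcal O$ is small enough, each smooth datum in
$\mathcal O$ has a field in the concentric ball of half the radius. By
uniqueness, the field of the solution agrees with the one given by
Theorem \ref{the:system}, which is bounded in every $H^m$ on $[-T,T]$.
So the smooth solution exists on $[-T,T]$. If the energy
$\frac12\|u_0\|^2$ is small, we can take any $T$.

To obtain the continuous extension, we must show that the solutions
$\phi^n$ converge in $C([-T,T];\EE)$ whenever their smooth data converge
to a point of $\mathcal O$. Their fields converge to some $u$ in
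$C([-T,T];L^2)$. By the first paragraph, the maps $\phi^n(t)$ lie in a
compact subset of $\EE$. Moreover
$\partial_t\phi^n=\sum_l\partial_l(\phi^n\times\partial_l\phi^n)$ is
bounded in $H^{-1}$. By the Arzel\`a--Ascoli theorem the sequence is
precompact in $C([-T,T];\EE)$. Its limit points are weak solutions of
\eqref{eq:sm} with the same datum.

Let $\phi,\phi'$ be two limit points. If $u=0$, both are constant.
Otherwise $\phi(t)$ is never constant, by conservation of $\|u\|$. For
each $t$, the two maps have frames $O,O'$ which solve \eqref{eq:frame}
with the same $u(t)$. Then $O'O^{\mathsf T}$ has zero gradient, so that
$\phi'(t)=\mathcal R(t)\phi(t)$ with $\mathcal R(t)\in SO(3)$. Near any
given time we can choose test functions $\zeta_1,\zeta_2$ such that the
vectors $b_l(t)=\int\phi(t)\zeta_l\,dx$ are linearly independent. By the
equation, $b_l$ and $\mathcal Rb_l$ are $C^1$, and
$\partial_t(\mathcal Rb_l)=\mathcal R\,\partial_tb_l$. Thus $\mathcal R$
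is $C^1$ and $(\partial_t\mathcal R)b_l=0$ for $l=1,2$, which forces
$\partial_t\mathcal R=0$. Since $\phi(0)=\phi'(0)$, we have
$\mathcal R=1$ and $\phi=\phi'$.
\end{proof}

\end{document}
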